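\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}

\title{On the termination of flops for pseudoeffective line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
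We study sequences of flops directed by a pseudoeffective line bundle, no power of which is assumed to have a section. We prove that they terminate for compact K\"ahler manifolds of any dimension, and for terminal projective varieties of dimension at most four. There are two applications to Calabi--Yau varieties. In dimension at most four, every rational class in the closed movable cone becomes nef after finitely many flops. In dimension three, every pseudoeffective $\Q$-divisor has a birational Zariski decomposition with rational coefficients. Termination and both applications fail for $\mathbb R$-divisors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent We work over $\mathbb C$, and we write line bundles additively. Let $X$ be either a compact K\"ahler manifold with a line bundle $L$, or a normal $\Q$-factorial projective variety with a $\Q$-divisor $L$. An \emph{$L$-flop} is a diagram
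$$X\xrightarrow{\ f\ } Z\xleftarrow{\ f^+\ } X^+$$
with the following properties. The space $X^+$ is of the same kind as $X$, and $Z$ is normal. The morphisms $f$ and $f^+$ are projective and bimeromorphic, and their exceptional loci $\Gamma$ and $\Gamma^+$ are non-empty of codimension at least two. Both $K_X$ and $K_{X^+}$ are numerically trivial over $Z$. Finally, $-L$ is $f$-ample and the strict transform $L^+$ of $L$ is $f^+$-ample. In a \emph{sequence of $L$-flops}
\begin{equation}\label{seq}
X=X_0\dto X_1\dto X_2\dto\cdots
\end{equation}
the step $X_n\dto X_{n+1}$ is a flop for the strict transform $L_n$ of $L$. We denote its exceptional loci by $\Gamma_n\subset X_n$ and $\Gamma_n^+\subset X_{n+1}$.

Such a sequence can be infinite if $L$ has no positivity, as happens along a fibre of type $I_2$ of an elliptic threefold (see \cite{Kaw97}, \cite{Les16}). If $X$ is terminal and $L$ is effective, then the steps are flips for a klt pair, and the sequence is expected to be finite. It is natural to ask what happens on the boundary of the effective cone. For $\mathbb R$-divisors termination fails there. Oguiso \cite{Ogu14} found a Calabi--Yau threefold of Picard number two on which infinitely many flops lead towards each boundary ray of the movable cone, and Lesieutre \cite{Les14} used flops to construct a pseudoeffective $\mathbb R$-divisor with no weak Zariski decomposition. The classes in these examples are irrational, which leaves the following question.

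\begin{question}\label{q}
Let $L$ be a pseudoeffective line bundle on a manifold, or on a variety with terminal singularities. Is every sequence of $L$-flops finite?
\end{question}

\noindent For effective $L$, termination is due to Kawamata and Koll\'ar in dimension three (see \cite{Kaw88}, \cite{Kol89}) and to Matsuki in dimension four (see \cite{Mat91}, also \cite{Fuj04}). For effective $L$ and smooth projective $X_n$, it follows in all dimensions from the work of Shokurov \cite{Sho04} and of Ein, Musta\c t\u a and Yasuda \cite{EMY03}; see \cite{MZ13} for the hyperk\"ahler case. These proofs measure the singularities of an effective divisor, so they do not apply to a class which is only a limit of effective ones. We remove the effectivity hypothesis in all three cases.

\begin{theorem}\label{main}
Let $L$ be a pseudoeffective line bundle on $X$. A sequence \eqref{seq} of $L$-flops is finite in each of the following cases.
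\begin{enumerate}
\item The $X_n$ are compact K\"ahler manifolds, of any dimension.
\item The $X_n$ are $\Q$-factorial terminal projective varieties of dimension at most four.
\end{enumerate}
\end{theorem}

\noindent Let $\Mov(X)$ be the closure of the cone spanned by the linear systems without fixed components. If $X$ is a smooth projective threefold and the class of $L$ lies in $\Mov(X)$, we also show that there are at most $L^2\cdot H$ flops, for any ample line bundle $H$ (Theorem \ref{bound}).

Both parts of Theorem \ref{main} come from the next statement, which removes the exceptional loci one codimension at a time.

\begin{theorem}\label{key}
Let $L$ be a pseudoeffective line bundle on $X$, let \eqref{seq} be an infinite sequence of $L$-flops, and let $c\geq2$ be an integer. Assume that for every $n$,
\begin{enumerate}
\item[(a)] $\Sing X_n$ has codimension greater than $c$;
\item[(b)] only finitely many divisors of log discrepancy $c$ over $X_n$ have centre in $\Sing X_n$;
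\item[(c)] $\Gamma_n$ and $\Gamma_n^+$ have codimension at least $c$.
\end{enumerate}
Then $\Gamma_n$ and $\Gamma_n^+$ have codimension at least $c+1$ for all large $n$.
\end{theorem}

\noindent The proof replaces the missing effective divisor by a closed positive current in $c_1(L)$. Its Lelong numbers are arbitrary real numbers, and may be positive on a Zariski dense set. However, a flop changes the relevant ones by integers. So only the upper level sets at integer heights matter, and these are analytic by Siu's theorem \cite{Siu74}. The other ingredients are classical. The use of divisors of small discrepancy is due to Shokurov \cite{Sho85}, and the count of cycle classes to Kawamata, Matsuda and Matsuki \cite{KMM87}. Our induction on the height is modelled on the inductions on boundary coefficients in \cite{Fuj04} and \cite{AHK07}.

By a \emph{Calabi--Yau variety} we mean a $\Q$-factorial terminal projective variety $X$ with $K_X\sim_\Q0$. Kawamata \cite{Kaw97} showed in dimension three that an \emph{effective} class in $\Mov(X)$ becomes nef after finitely many flops. The cone conjecture of Morrison and Kawamata (see \cite{Mor96}, \cite{Kaw97}) predicts the same for every rational class. Theorem \ref{main} gives this unconditionally.

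\begin{theorem}\label{movable}
Let $X$ be a Calabi--Yau variety of dimension at most four, and let $D$ be a $\Q$-divisor whose class lies in $\Mov(X)$. Then $D$ becomes nef after a finite sequence of $D$-flops.
\end{theorem}

\noindent In dimension three we can also handle divisorial contractions.

\begin{theorem}\label{zariski}
Let $D$ be a pseudoeffective $\Q$-divisor on a Calabi--Yau threefold $X$. Then every $D$-minimal model program terminates. In particular, there are a Calabi--Yau threefold $Y$, isomorphic to $X$ in codimension one, and a birational morphism $g:Y\to X'$ such that the strict transform of $D$ is
$$D_Y=g^*D'+N,$$
where $D'$ is a nef $\Q$-divisor and $N$ is an effective $g$-exceptional $\Q$-divisor.
\end{theorem}

\noindent For Zariski decompositions in higher dimensions and their relation to minimal models, see for example \cite{Nak04} and \cite{Bir12}. We do not answer Question \ref{q} for singular varieties of dimension five or more; see Remark \ref{last}.

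\section{Basic properties of flops}

\noindent This section gathers the standard facts that we need. Put $d=\dim X$. We write $A(E,X)$ for the log discrepancy of a prime divisor $E$ over $X$. If $V\subset X$ is an irreducible subvariety of codimension at least two which is not contained in $\Sing X$, then $E_V$ denotes the divisor obtained by blowing up $V$ along its general points.

We use the negativity lemma in the following form (see \cite[Lemma 3.39]{KM98}, and \cite{Wan21} for analytic spaces). Let $W\to Z$ be a projective bimeromorphic morphism of normal spaces, and let $F$ be an exceptional $\Q$-Cartier divisor such that $-F$ is nef over $Z$. Then $F$ is effective, and its support contains every fibre that it meets.

\begin{proposition}\label{flop}
Let $X\to Z\leftarrow X^+$ be an $L$-flop. Let $p:W\to X$ and $q:W\to X^+$ be a common resolution, projective over $Z$, and let $F$ be the exceptional $\Q$-divisor with $p^*L=q^*L^++F$. Then the following assertions hold.
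\begin{enumerate}
\item The flop induces an isomorphism $X\setminus\Gamma\cong X^+\setminus\Gamma^+$.
\item $F$ is effective, and its support is $p^{-1}(\Gamma)=q^{-1}(\Gamma^+)$.
\item $A(E,X)=A(E,X^+)$ for every prime divisor $E$ over $X$.
\item $\dim\Gamma+\dim\Gamma^+\geq d-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $f$ is an isomorphism over a neighbourhood of $z\in Z$. As $f^+$ is small, $L^+$ is a pullback from $Z$ over this neighbourhood. Since it is also $f^+$-ample, $f^+$ is an isomorphism there. By symmetry $f(\Gamma)=f^+(\Gamma^+)$. Call this set $B$. Zariski's main theorem shows that $\Gamma$ and $\Gamma^+$ are the full preimages of $B$, which gives (1).

The divisor $F$ lies over $B$, and $-F$ is nef over $Z$. The fibre of $W$ over a point of $B$ contains a curve which is not contracted by $p$, and $F$ has negative degree on it. Hence (2) follows from the negativity lemma. The same lemma, applied to $\pm(p^*K_X-q^*K_{X^+})$, gives (3).

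For (4), note that $F$ is the pullback of a $\Q$-Cartier divisor on the normalized graph of $X\dto X^+$. That divisor is non-zero by (2), and its support maps finitely to $\Gamma\times\Gamma^+$.
\end{proof}

\noindent Now consider a sequence \eqref{seq}. By Proposition \ref{flop}, the number $A(E)=A(E,X_n)$ does not depend on $n$. Let $p_0:W\to X_0$ and $p_n:W\to X_n$ be a common resolution on which $E$ appears, and set
$$\delta_n(E)=\ord_E(p_0^*L_0-p_n^*L_n).$$
These numbers have the following properties.
\begin{enumerate}
\item[(D1)] $0=\delta_0(E)\leq\delta_1(E)\leq\delta_2(E)\leq\cdots$.
\item[(D2)] $\delta_{n+1}(E)>\delta_n(E)$ if and only if the centre of $E$ on $X_n$ lies in $\Gamma_n$, if and only if its centre on $X_{n+1}$ lies in $\Gamma_n^+$.
\item[(D3)] If $L_0$ is a line bundle and the centre of $E$ on $X_n$ is not contained in $\Sing X_n$, then $\delta_n(E)$ is an integer.
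\end{enumerate}
The first two follow from Proposition \ref{flop}(2). The third holds because $L_n$ is then a line bundle on the smooth locus $X_n^{\reg}$.

\begin{lemma}\label{disc}
Let $E$ be an exceptional prime divisor over $X$.
\begin{enumerate}
\item If the centre $V$ of $E$ has codimension $c$ and is not contained in $\Sing X$, then $A(E,X)\geq c$. Equality holds if and only if $E=E_V$.
\item If $X$ is $\Q$-factorial, terminal and projective, then only finitely many $E$ with $A(E,X)\leq2$ have centre in $\Sing X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may shrink $X$ so that $X$ and $V$ are smooth. If $X'$ is the blowup of $V$, then
$$A(E,X)=A(E,X')+(c-1)\ord_E(E_V)\geq1+(c-1).$$
Equality forces $A(E,X')=1$, so that $E$ is a divisor on $X'$, necessarily $E_V$. Conversely $A(E_V,X)=c$.

For (2), let $\pi:\widetilde X\to X$ be a resolution and write $K_{\widetilde X}=\pi^*K_X+\sum a_iG_i$, where the $G_i$ are the exceptional divisors and $a_i>0$. Since $X$ is $\Q$-factorial, $\pi^{-1}(\Sing X)\subset\bigcup G_i$. If $E$ has centre in $\Sing X$ and is none of the $G_i$, then it is exceptional over $\widetilde X$ with centre in some $G_i$. Thus $A(E,X)>A(E,\widetilde X)\geq2$.
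\end{proof}

\noindent For a compact analytic set $Y$, let $b_k(Y)$ be the dimension of the subspace of $H_{2k}(Y,\Q)$ spanned by the $k$-dimensional subvarieties. The next lemma is the cycle count of \cite[Section 5-1]{KMM87}.

\begin{lemma}\label{cycles}
Consider an $L$-flop, and let $Y\subset X$ and $Y^+\subset X^+$ be closed analytic subsets which correspond to each other on $X\setminus\Gamma\cong X^+\setminus\Gamma^+$. Assume that $\dim(Y^+\cap\Gamma^+)<k$. Then $b_k(Y^+)\leq b_k(Y)$. The inequality is strict if $Y\cap\Gamma$ contains a $k$-dimensional subvariety.
\end{lemma}

\begin{proof}
Put $U=Y\setminus\Gamma\cong Y^+\setminus\Gamma^+$, and consider the restriction maps to Borel--Moore homology
$$H_{2k}(Y,\Q)\xrightarrow{\ r\ }H^{BM}_{2k}(U,\Q)\xleftarrow{\ r^+\ }H_{2k}(Y^+,\Q).$$
The map $r^+$ is injective because $H_{2k}(Y^+\cap\Gamma^+,\Q)=0$. Every $k$-dimensional subvariety of $Y^+$ meets $U$, so it has a strict transform in $Y$ with the same restriction to $U$. Hence $b_k(Y^+)$ is at most the rank of $r$ on the span of the cycle classes. A $k$-dimensional subvariety of $Y\cap\Gamma$ gives a cycle class in the kernel of $r$. This class is non-zero, since it has positive degree with respect to a K\"ahler or ample class on $X$.
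\end{proof}

\section{Movable line bundles on smooth threefolds}

\noindent Before turning to the general case, we treat a situation in which integrality gives an explicit bound.

\begin{theorem}\label{bound}
Let $X$ be a smooth projective threefold with an ample line bundle $H$, and let $L$ be a line bundle whose class lies in $\Mov(X)$. Then every sequence of $L$-flops of projective varieties starting from $X$ has length at most $L^2\cdot H$.
\end{theorem}

\noindent We first bound the numbers $\delta_n(E_C)$, where $C$ is a curve in $X$.

\begin{lemma}\label{squares}
In the situation of Theorem \ref{bound}, let $C_1,\dots,C_s$ be distinct irreducible curves in $X$. Then for every $n$,
$$\sum_i\delta_n(E_{C_i})^2\,(H\cdot C_i)\leq L^2\cdot H.$$
\end{lemma}

\begin{proof}
For a $\Q$-divisor $M$ on $X$ with strict transform $M_n$ on $X_n$, let $\ell_i(M)$ be the coefficient of $E_{C_i}$ in $p_0^*M-p_n^*M_n$. By the negativity lemma, $\ell_i$ vanishes on numerically trivial divisors. So it is a linear form on $N^1(X)$, and $\ell_i(L)=\delta_n(E_{C_i})\geq0$.

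Suppose that $|M|$ has no fixed component, and choose members $B$ and $B'$ without common components. As $p_n^*B_n$ is effective, we have $\mult_{C_i}B\geq\ell_i(M)$, and likewise for $B'$. The effective cycle $B\cdot B'$ contains $C_i$ with multiplicity at least $\mult_{C_i}B\cdot\mult_{C_i}B'$. Therefore
$$\sum_i\max\{\ell_i(M),0\}^2\,(H\cdot C_i)\leq M^2\cdot H.$$
This inequality is homogeneous and continuous in $M$, so it holds on $\Mov(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
Consider a sequence of length $N$. The $X_n$ are terminal by Proposition \ref{flop}(3), so they have isolated singularities. For each $n<N$, choose a curve in $\Gamma_n^+$ and let $E_n$ be the divisor obtained by blowing it up. Then $A(E_n)=2$. By Lemma \ref{disc}, $E_n=E_C$ for some curve $C\subset X$.

Let $m_C$ be the number of indices $n$ with $E_n=E_C$. For each of them, $\delta_{n+1}(E_C)$ is an integer larger than $\delta_n(E_C)$, by (D2) and (D3). Hence $\delta_N(E_C)\geq m_C$, and Lemma \ref{squares} yields
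$$N=\sum_C m_C\leq\sum_C m_C^2\,(H\cdot C)\leq L^2\cdot H.\qedhere$$
\end{proof}

\begin{remark}
Equality can occur. Let $X$ be the blowup of $\P^3$ at two points, with hyperplane class $h$ and exceptional divisors $G_1,G_2$. Take $L=h-G_1-G_2$ and $H=3h-G_1-G_2$. Then $L^2\cdot H=1$, and the line through the two points has an $L$-flop.
\end{remark}

\section{Upper level sets of Lelong numbers}

\noindent This section contains the proof of Theorem \ref{key}. In the first subsection, we follow a positive current along a sequence of flops. In the second, we apply Lemma \ref{cycles} to its upper level sets.

\subsection{Lelong numbers along a sequence of flops}

Let $T$ be a closed positive $(1,1)$-current on a complex manifold, and let $\nu(T,x)$ be its Lelong number at $x$. Siu's theorem \cite{Siu74} states that $\{x:\nu(T,x)\geq t\}$ is a closed analytic set for every $t$. For an irreducible subvariety $V$, put $\nu(T,V)=\inf_{x\in V}\nu(T,x)$. If $V$ is smooth and $\varphi$ is a local potential of $T$, then $\nu(T,V)\geq t$ if and only if
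$$\varphi\leq t\log\operatorname{dist}(\,\cdot\,,V)+O(1)$$
locally along $V$. In particular, $\nu(T,V)$ equals the Lelong number of the pullback of $T$ along the exceptional divisor of the blowup of $V$.

Let \eqref{seq} be a sequence of flops for a pseudoeffective line bundle $L$. For each $n$, fix a resolution $\widetilde X_n\to X_n$ which is an isomorphism over $X_n^{\reg}$. The pullback of $L$ to $\widetilde X_0$ has a singular Hermitian metric with plurisubharmonic weights. This is the definition of pseudoeffectivity in the K\"ahler case, and is proved in \cite{Dem92} in the projective case. Fix such a metric, and let $T$ be its curvature current. For a prime divisor $E$ on a smooth model dominating $\widetilde X_0$, let $\nu(E)$ be the Lelong number of the pullback of $T$ along $E$.

\begin{proposition}\label{current}
There are closed positive $(1,1)$-currents $T_n$ on $X_n^{\reg}$ with the following properties.
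\begin{enumerate}
\item If $V\subset X_n$ is irreducible of codimension at least two and is not contained in $\Sing X_n$, then
$$\nu(T_n,V)=\nu(E_V)-\delta_n(E_V).$$
\item For $t\geq0$, the closure $\Lambda_n(t)$ in $X_n$ of $\{x\in X_n^{\reg}:\nu(T_n,x)\geq t\}$ is analytic. A subvariety $V$ as in (1) lies in $\Lambda_n(t)$ if and only if $\nu(T_n,V)\geq t$.
\item $\Lambda_n(t)$ and $\Lambda_{n+1}(t)$ correspond to each other on $X_n\setminus\Gamma_n\cong X_{n+1}\setminus\Gamma_n^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
The manifolds $X_0^{\reg}$ and $X_n^{\reg}$ are isomorphic outside analytic subsets of codimension at least two, and plurisubharmonic functions extend uniquely across such subsets. So our metric induces a metric with plurisubharmonic weights on $L_n|_{X_n^{\reg}}$. Let $T_n$ be its curvature current. Uniqueness of the extension gives (3).

Let $W$ be a smooth model dominating $\widetilde X_0$ and $\widetilde X_n$, and let $T_W$ be the pullback of $T$. Put $F=p_0^*L_0-p_n^*L_n$. Over $X_n^{\reg}$, the weights of the two pulled back metrics differ by $\log|s|$, where $s$ is a local equation of $F$. The Poincar\'e--Lelong formula gives
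$$T_W=p_n^*T_n+[F]\qquad\text{on }p_n^{-1}(X_n^{\reg}).$$
Choosing $W$ so that $E_V$ appears on it, and taking Lelong numbers along $E_V$, we obtain (1).

The same formula shows that the pushforward of $T_W$ to $\widetilde X_n$ extends $T_n$. By Siu's theorem, its upper level set at height $t$ is analytic in $\widetilde X_n$. The set $\Lambda_n(t)$ is the image of those components which meet the preimage of $X_n^{\reg}$. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{key}}

We now assume the hypotheses of Theorem \ref{key}. An irreducible component of $\Gamma_n$ or of $\Gamma_n^+$ will be called \emph{large} if it has codimension exactly $c$. By (a), a large component is not contained in the singular locus. The next lemma is the only place where we need $L$ to be a line bundle rather than a real class.

\begin{lemma}\label{drop}
The following assertions hold.
\begin{enumerate}
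\item The numbers $\nu(T_n,V)$, for $n\geq0$ and $V$ a large component of $\Gamma_n$, are bounded.
\item Fix $s\geq0$. For all sufficiently large $n$ and every large component $V^+$ of $\Gamma_n^+$, there are an index $j\geq s$ and a large component $V$ of $\Gamma_j$ such that
$$\nu(T_{n+1},V^+)\leq\nu(T_j,V)-1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation. Let $E$ be a divisor with $A(E)=c$ whose centre on $X_s$ is not contained in $\Sing X_s$. Assume that its centre on $X_n$ lies in $\Gamma_n$ for some $n\geq s$, and let $j$ be the least such index. Then $X_s\dto X_j$ is an isomorphism at a general point of the centre of $E$. Thus the centre $V$ of $E$ on $X_j$ is not contained in $\Sing X_j$. Its codimension is at most $c$ by Lemma \ref{disc}, and at least $c$ by (c). Hence $V$ is a large component of $\Gamma_j$ and $E=E_V$. It follows also that $E$ is obtained by blowing up its centre on $X_s$.

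For (1), Proposition \ref{current} and (D1) give $\nu(T_n,V)\leq\nu(E_V)$. By (b), only finitely many of the divisors $E_V$ have centre in $\Sing X_0$. For the others, the observation with $s=0$ shows that $\nu(E_V)$ is the Lelong number of $T$ along a subvariety of $\widetilde X_0$. These numbers are bounded because $\widetilde X_0$ is compact.

For (2), we first note that a fixed divisor $E$ can be of the form $E_{V^+}$, with $V^+$ a large component of $\Gamma_n^+$, for only finitely many $n$. Indeed, for each such $n$ the number $\delta_{n+1}(E)$ is an integer larger than $\delta_n(E)$, and it is at most $\nu(E)$ because $\nu(T_{n+1},V^+)\geq0$. So by (b), once $n$ is large, the centre of $E=E_{V^+}$ on $X_s$ is not contained in $\Sing X_s$. Its centre on $X_n$ lies in $\Gamma_n$ by (D2). The observation gives an index $j$ with $s\leq j\leq n$ and a large component $V$ of $\Gamma_j$ with $E=E_V$. By Proposition \ref{current},
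$$\nu(T_j,V)-\nu(T_{n+1},V^+)=\delta_{n+1}(E)-\delta_j(E).$$
The right hand side is positive by (D1) and (D2), and is an integer by (D3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
For an integer $m\geq0$, consider the following two statements.
\begin{enumerate}
\item[$(P_m)$] For all large $n$, every large component $V$ of $\Gamma_n$ has $\nu(T_n,V)<m$.
\item[$(P_m^+)$] For all large $n$, every large component $V^+$ of $\Gamma_n^+$ has $\nu(T_{n+1},V^+)<m$.
\end{enumerate}
By Lemma \ref{drop}(1), $(P_m)$ holds for some $m\geq1$. By Lemma \ref{drop}(2), applied with $s$ large, $(P_{m+1})$ implies $(P_m^+)$.

We claim that $(P_m^+)$ implies $(P_m)$. Put $k=d-c$ and $\Lambda_n=\Lambda_n(m)$. By (c), the irreducible $k$-dimensional subvarieties of $\Gamma_n^+$ are its large components. Thus $(P_m^+)$ and Proposition \ref{current}(2) give
$$\dim(\Lambda_{n+1}\cap\Gamma_n^+)<k$$
for all large $n$. For these $n$, Proposition \ref{current}(3) and Lemma \ref{cycles} show that $b_k(\Lambda_{n+1})\leq b_k(\Lambda_n)$, with strict inequality whenever $\Lambda_n$ contains a large component of $\Gamma_n$. As the $b_k(\Lambda_n)$ are non-negative integers, this happens only finitely often. The claim follows.

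By descending induction on $m$, we obtain $(P_0^+)$ and $(P_0)$. Since Lelong numbers are non-negative, neither $\Gamma_n$ nor $\Gamma_n^+$ has a large component when $n$ is large.
\end{proof}

\section{Termination and Calabi--Yau varieties}

\noindent We now deduce Theorem \ref{main}, and then Theorems \ref{movable} and \ref{zariski}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the sequence is infinite.

In case (1), conditions (a) and (b) of Theorem \ref{key} are vacuous. Each $L_n$ is a line bundle, and it is pseudoeffective by the proof of Proposition \ref{current}. Hence we may discard finitely many steps at any time. Applying Theorem \ref{key} for $c=2,3,\dots,d$ in turn, we find that $\Gamma_n$ is empty for large $n$. This is a contradiction.

In case (2), take $c=2$. Condition (a) holds because terminal varieties are smooth in codimension two \cite[Corollary 5.18]{KM98}, and (b) holds by Lemma \ref{disc}. So for large $n$,
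$$\dim\Gamma_n+\dim\Gamma_n^+\leq2(d-3)<d-1.$$
This contradicts Proposition \ref{flop}(4).
\end{proof}

\noindent On a variety with trivial canonical class, the steps of a minimal model program exist for any pseudoeffective divisor.

\begin{lemma}\label{steps}
Let $X'$ be a $\Q$-factorial canonical projective variety with $K_{X'}\sim_\Q0$, and let $D$ be a pseudoeffective $\Q$-divisor which is not nef. Then there is a $D$-negative extremal ray. Every such ray has a birational contraction, and if this contraction is small, then its $D$-flop exists.
\end{lemma}

\begin{proof}
Since $D$ is not nef, it is negative on some extremal ray $R$ of the closed cone of curves. Given such a ray, choose a small ample $\Q$-divisor $H$ with $(D+H)\cdot R<0$. As $D+H$ is big, it is $\Q$-linearly equivalent to an effective $\Q$-divisor $B$. For small rational $\varepsilon>0$, the pair $(X',\varepsilon B)$ is klt and $R$ is $(K_{X'}+\varepsilon B)$-negative. By the cone theorem \cite[Theorem 3.7]{KM98}, $R$ has a contraction $f:X'\to Z$. It is birational because the contracted curves lie in $B$.

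If $f$ is small, the $(K_{X'}+\varepsilon B)$-flip exists by \cite[Corollary 1.4.1]{BCHM10}. For some rational $\lambda>0$, the divisor $D-\lambda B$ is trivial on $R$, and hence is $\Q$-linearly equivalent to a pullback from $Z$. So this flip is a $D$-flop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{movable}]
We may assume that $D$ is Cartier. If $D$ is not nef, take a contraction as in Lemma \ref{steps}. It is small, for an exceptional divisor would be a fixed component of every linear system whose ray is close to that of $D$. After the flop we have a Calabi--Yau variety, and the class of $D$ is still in the closed movable cone. By Theorem \ref{main}, this can be repeated only finitely many times.
\end{proof}

\noindent For the rest of the proofs, $X$ is a Calabi--Yau threefold. We call $X'$ a \emph{model} of $X$ if it is a normal $\Q$-factorial projective variety with a birational map $X\dto X'$ whose inverse contracts no divisor. Fix $r\geq1$ with $rK_X\sim0$. Then $rK_{X'}\sim0$, and log discrepancies over $X$ and $X'$ agree. Thus $X'$ is canonical, and its exceptional divisors of log discrepancy one are the divisors on $X$ which are contracted. There are fewer than $\rho(X)$ of them. By \cite[Corollary 1.4.3]{BCHM10}, any subset of them can be extracted by a projective birational morphism from another model.

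The following lemma is a version of a well-known argument of Kawamata and Shokurov which bounds indices by lengths of extremal curves.

\begin{lemma}\label{index}
There is an integer $I\geq1$ such that $IB$ is Cartier for every Weil divisor $B$ on every model $X'$ of $X$.
\end{lemma}

\begin{proof}
Let $s<\rho(X)$ be the number of divisors contracted by $X\dto X'$. It suffices to find, by induction, an integer $I_s$ for each value of $s$. If $s=0$, then $X'$ is terminal. At a terminal threefold point, the Cartier index of any $\Q$-Cartier Weil divisor divides that of the canonical divisor \cite[Corollary 5.2]{Kaw88}. So we can take $I_0=r$.

Let $s>0$, and let $h:X''\to X'$ extract exactly one divisor $G$ of log discrepancy one. Since $X'$ is $\Q$-factorial, $h$ has relative Picard number one and $-G$ is $h$-ample. We claim that some curve $C$ contracted by $h$ satisfies
$$0<-G\cdot C\leq3.$$
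Let $S$ be the minimal resolution of the normalization of $G$. By adjunction (see \cite[Section 4.1]{Kol13}), we have $G|_S\equiv(K_{X''}+G)|_S\equiv K_S+\Delta$ with $\Delta$ effective. If $h(G)$ is a curve, let $C$ be a component of a general fibre of $S\to h(G)$. If $h(G)$ is a point, then $-K_S$ is big, so $S$ is $\P^2$ or has a fibration with general fibre $\P^1$. In this case let $C$ be a general line or fibre. In all cases $0<-G\cdot C\leq-K_S\cdot C\leq3$, and the image of $C$ proves the claim.

Put $J=I_{s-1}$, and write $h^*B=B''+aG$, where $B''$ is the strict transform. Then
$$a=\frac{JB''\cdot C}{-JG\cdot C}$$
is a quotient of integers with denominator at most $3J$. Hence $I_s\,h^*B$ is Cartier for $I_s=J\cdot(3J)!$. The morphism $h$ is a negative extremal contraction for the klt pair $(X'',\varepsilon G)$ with $\varepsilon$ small. So a line bundle of degree zero on its fibres descends to $X'$ \cite[Theorem 3.7]{KM98}, and $I_sB$ is Cartier.
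\end{proof}

\begin{proof}[Proof of Theorem \ref{zariski}]
We may assume that $D$ is Cartier. By Lemma \ref{steps}, a $D$-minimal model program can be run, and all of its varieties are models of $X$. Suppose that it is infinite. Divisorial contractions lower the Picard number, so from some point on it is a sequence of flops
$$X_n'\to Z_n\leftarrow X_{n+1}'$$
for the pushforwards $D_n'$ of $D$.

Let $G_1,\dots,G_s$ be the divisors contracted by $X\dto X_n'$; they do not depend on $n$. Let $a_{i,n}$ be the coefficient of $G_i$ in $D$ minus its coefficient in the pullback of $D_n'$. By Proposition \ref{flop}, $a_{i,n}$ is non-decreasing in $n$. By Lemma \ref{index}, it lies in $\frac1I\Z$. The divisor $D-\sum_ia_{i,n}G_i$ is the pushforward to $X$ of a pullback of $D_n'$, so it is pseudoeffective. Intersecting it with the square of an ample divisor, we see that the $a_{i,n}$ are bounded. After discarding finitely many steps, we may therefore assume that they are independent of $n$.

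We now lift the flops to terminal varieties. Let $g_n:Y_n\to X_n'$ extract all the $G_i$. Then $Y_n$ is a Calabi--Yau threefold and $P_n=g_n^*D_n'$ is pseudoeffective. Since $Y_n\to Z_n$ is birational, $P_n$ is $\Q$-linearly equivalent over $Z_n$ to an effective divisor $B$, which is big over $Z_n$. Apply \cite[Corollary 1.4.2]{BCHM10} and the base point free theorem to $(Y_n,\varepsilon B)$. We obtain a finite $P_n$-minimal model program $Y_n\dto Y_{n+1}$ over $Z_n$, at the end of which the pushforward $P_{n+1}$ of $P_n$ is semiample over $Z_n$. Its relative ample model is that of $D_n'$, namely $X_{n+1}'$. Thus there is a morphism $g_{n+1}:Y_{n+1}\to X'_{n+1}$ with $P_{n+1}=g_{n+1}^*D_{n+1}'$.

This program has at least one step, because $P_n$ is not nef over $Z_n$. The only divisors it could contract are the $G_i$, and contracting $G_i$ would give $a_{i,n+1}>a_{i,n}$. So it consists of flops, and we can repeat the construction starting from $g_{n+1}$. The result is an infinite sequence of flops of terminal threefolds for a single pseudoeffective $\Q$-divisor. Passing to a Cartier multiple, we contradict Theorem \ref{main}.

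Hence the program ends with a model $X'$ on which the pushforward $D'$ of $D$ is nef. Let $g:Y\to X'$ extract all the divisors contracted by $X\dto X'$. Then $Y$ is a Calabi--Yau threefold isomorphic to $X$ in codimension one. The $\Q$-divisor $N=D_Y-g^*D'$ is $g$-exceptional, and it is effective because every step of the program is $D$-negative.
\end{proof}

\begin{remark}\label{last}
The proof of Theorem \ref{movable} works in every dimension provided that all the flops of $X$ remain smooth. For terminal varieties of dimension at least five, our argument shows only that all but finitely many $L$-flops in a sequence are isomorphisms in codimension two. Beyond that, the exceptional loci can lie in the singular locus, where (D3) is not available. We expect nevertheless that Question \ref{q} has a positive answer in all dimensions.
\end{remark}

\end{document}
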